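\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\cA{\mathcal A}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cU{\mathcal U}
\def\sD{\mathsf D}
\def\fS{\mathfrak S}
\def\eps{\varepsilon}

\begin{document}

\title[The rho invariant and the Ruelle zeta function]{The rho invariant
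  of a contact three-manifold\\ and the zeros of its Ruelle zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We consider any Anosov Reeb flow on a closed three-manifold, and any
  unitary representation of the fundamental group. We prove that the
  Atiyah--Patodi--Singer rho invariant is, up to explicit Betti numbers,
  twice the regularised excess of zeros of the twisted Ruelle zeta
  function in the right half-plane. This is an identity of real numbers,
  and it requires no symmetry, pinching or acyclicity. It is a
  counterpart for eta invariants of Fried's formula for the analytic
  torsion. The proof identifies the growing resonant states of the flow
  with the positive spectral space of the middle operator of Rumin's
  complex.
\end{abstract}

\maketitle

\emph{\small Les bons comptes font les bons amis.}

\section{Introduction}

Throughout this paper $M$ is a closed connected three-manifold, with a
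smooth contact form $\theta$ whose Reeb field $T$ generates an Anosov flow
$\varphi_t$. Thus $H=\ker\theta$ is the sum of two invariant line fields
$E_u$ and $E_s$, which the flow expands and contracts exponentially.
Geodesic flows of surfaces of variable negative curvature are of this
kind, and there are also examples on hyperbolic three-manifolds \cite{FH}.

We orient $M$ by $\theta\wedge d\theta$, and fix a representation
$\rho:\pi_1(M)\to U(r)$ with flat bundle $V$. Our aim is to read the
spectral asymmetry of $(M,\rho)$ from the closed orbits of the flow.

\subsection{Around eta invariants and closed orbits}

Given a Riemannian metric, let $\eta_\rho$ be the eta invariant of the odd
signature operator, or equivalently of $*d$ on coexact $V$-valued
one-forms. The index $1$ will always refer to the trivial line bundle. By
\cite{APS2}, the \emph{rho invariant}
\[
  \tilde\eta(M,\rho)=\eta_\rho-r\,\eta_1\in\R
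\]
does not depend on the metric. We set in the same way
$\tilde b_k=\dim H^k(M,\rho)-r\dim H^k(M,\C)$.

Rumin \cite{Rumin24} expressed both the contact analytic torsion and the
contact eta invariant of a CR Seifert manifold as sums over the closed
Reeb orbits. His flows are periodic and isometric. For flows without
symmetry, our knowledge of the two invariants has been very unequal.

For the torsion, Fried \cite{Fried87} proposed a general formula: it
should be the value at zero of a Ruelle zeta function. This has been
studied in depth for Anosov flows. See \cite{DZ17,DGRS,CD} for positive
results, and \cite{BL} for counterexamples to the uncorrected statement in
higher dimension.

For the eta invariant, Millson \cite{Millson} found a formula in terms of
closed geodesics on hyperbolic manifolds. Moscovici and Stanton \cite{MS}
extended it to locally symmetric spaces, and there are convex cocompact
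and equivariant versions \cite{GMP,Li}. These results rest on the Selberg
trace formula, as those of \cite{Rumin24} rest on the Poisson formula. To
our knowledge no dynamical formula was available for a hyperbolic flow
that is not locally homogeneous.

\subsection{The rho invariant as a number of zeros}

We show that the function in Fried's conjecture also contains the rho
invariant. It is given for large $\re s$ by
\begin{equation}\label{eq:ruelle}
  \zeta_\rho(s)=\prod_\gamma
  \det\bigl(1-\epsilon(\gamma)\rho(\gamma)e^{-s\ell(\gamma)}\bigr).
\end{equation}
Here $\gamma$ runs over the primitive closed orbits, $\ell(\gamma)$ is the
period, $\rho(\gamma)$ is the holonomy of $V$, and $\epsilon(\gamma)=\pm1$
according to whether $E_u$ is orientable along $\gamma$ or not. This
function extends meromorphically to $\C$; see \cite{GLP,DZ16,DGRS}. Let
$\Sigma_\rho$ be the list of its zeros in $\{\re s>0\}$, repeated with
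their multiplicities, and put
\begin{equation}\label{eq:series}
  \vartheta_\rho(t)=\sum_{s\in\Sigma_\rho}e^{ts^2},\qquad
  Z_\rho(w)=\sum_{s\in\Sigma_\rho}s^{-w},
\end{equation}
with the principal branch of the power. The second series is a superzeta
function in the sense of \cite{Voros}.

The zeros lie in a vertical strip. For a hyperbolic surface their number
up to height $\lambda$ grows like $\lambda^2$. We prove in
Theorem~\ref{thm:main} that twisting by $\rho$ changes their regularised
number by a finite amount,
\[
  \nu(\rho)=\lim_{t\to0^+}\bigl(\vartheta_\rho(t)-r\,\vartheta_1(t)\bigr)
  =(Z_\rho-rZ_1)(0),
\]
and that
\begin{equation}\label{eq:main}
  \boxed{\ \tilde\eta(M,\rho)=2\nu(\rho)+\tilde b_1-\tilde b_0\ }
\end{equation}
The number $\nu(\rho)$ is defined by the periods and holonomies of the
closed orbits alone. The zeros move when $\theta$ is deformed, but
\eqref{eq:main} shows that $\nu(\rho)$ is a topological invariant. One
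consequence is a signature theorem for four-manifolds with a dynamical
boundary term, Corollary~\ref{cor:signature}.

\subsection{The role of the contact complex}

The bridge between the two sides of \eqref{eq:main} is the second order
operator $*D$ of Rumin's complex \cite{Rumin94}. Albin and Quan \cite{AQ}
proved that its relative eta invariant is $\tilde\eta(M,\rho)$. So the
problem is to count its positive eigenvalues. The Reeb flow does not
commute with $*D$, but it preserves the quadratic form of $(*D)^{-1}$.
This form is the helicity \cite{AK} of exact divergence free vector fields
tangent to $H$.

We show that the fields tangent to $E_u$ with zero helicity form a graph
over the \emph{whole} positive spectral space of $*D$, and that the
spectrum of the flow on this graph is $\Sigma_\rho$. No finite dimensional
error occurs here, which is why \eqref{eq:main} holds in $\R$ and not only
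modulo integers.

It remains to compare two regularised dimensions of the same space. Since
the counting functions are quadratic, the generator of the flow on the
graph must be known to depend locally on the geometry, up to an error in a
Schatten class $\fS_p$ with $p<2$. The regularity of $E_u$, due to Hurder
and Katok \cite{HK}, gives this for every $p>2$. A further gain, which
comes from hyperbolicity, takes us across the threshold.

Several ideas have antecedents. Invariant maximal semidefinite subspaces
are the central object of the theory of Pontryagin, Krein and Langer
\cite{AI}. Faure and Tsujii \cite{FT17,FT24} showed that the first band of
resonances of a contact Anosov flow is a quantisation of the flow, and
obtained Weyl laws from this. The horocyclic invariance of first band
resonant states is due to Flaminio and Forni \cite{FF} in constant
curvature, and to Faure and Guillarmou \cite{FG} in general. The
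cancellation of local terms between flat bundles is the mechanism of
\cite{APS3}. None of the results of \cite{AI,FT17,FT24,FF,FG} is used in
the proofs.

\section{Review of the contact complex and preliminary formulae}

By \cite{HK}, the line fields $E_u$ and $E_s$ are of class $C^{2-}$, that
is $C^\beta$ for every $\beta<2$.

We choose a smooth complex structure $J$ on $H$ such that
$g=d\theta(\cdot,J\cdot)$ is a metric on $H$ and
\begin{equation}\label{eq:adapted}
  \mathcal L_Tg>0\quad\text{on }E_u .
\end{equation}
To find one, note that for large $t_0$ the $C^1$ norm
$\int_0^{t_0}|d\varphi_tv|\,dt$ on $E_u$ has positive derivative along the
flow. Let $J_0$ send a unit vector $e\in E_u$ to the vector of $E_s$ with
$d\theta(e,J_0e)=1$. Then take for $J$ a smooth structure that is
$C^1$-close to $J_0$. We extend $g$ to $TM$ by adding $\theta^2$.

\subsection{The middle operator}

We identify horizontal one-forms with horizontal vector fields by means of
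$g$. We write $\langle\ ,\ \rangle$ for the $L^2$ pairing and $F^*$ for the
formal adjoint of an operator $F$. Let $d_H$ be the horizontal
differential on sections of $V$, and $\delta_H=d_H^*$.

Let $\Phi_t=e^{tX}$ be the push-forward by $\varphi_t$ on sections of
$H\otimes V$, so that $X=-\mathcal L_T$ on vector fields. Then $\Phi_t^*$
is the pull-back of forms, and $X^*=\mathcal L_T$ on forms. The invariant
map $u\mapsto i_ud\theta$ is $J$, hence $X^*=JXJ$. The operator
\[
  \tau=X+X^*
\]
is the symmetric endomorphism $\mathcal L_Tg$ of $H$. It anticommutes with
$J$.

For a horizontal form $\alpha$, the horizontal part of $d\alpha$ is
$(\delta_HJ\alpha)\,d\theta$. Rumin's operator \cite{Rumin94} is therefore
$D\alpha=\theta\wedge(X^*\alpha+d_H\delta_HJ\alpha)$. Since
$*(\theta\wedge\beta)=J\beta$, we get
\[
  \sD:=*D=-XJ+Jd_H\delta_HJ .
\]
This operator is symmetric, and $\sD d_H=0$. As $D$ and $d_H$ commute with
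the flow, we have
\begin{equation}\label{eq:basic}
  X=\sD J+Jd_H\delta_H,\qquad X\sD=-\sD X^*,\qquad XJd_H=-Jd_HT .
\end{equation}
We complete $\sD$ with the sign opposite to the one chosen in
\cite{Rumin24}, and set
\[
  S=\sD-d_H\delta_H=-XJ-\Box,\qquad \Box=d_H\delta_H-Jd_H\delta_HJ .
\]
Then $S^2$ is Rumin's fourth order Laplacian, and
$\ker S\simeq H^1(M,\rho)$. Since $\Box$ commutes with $J$,
\begin{equation}\label{eq:SJ}
  [S,J]=\tau .
\end{equation}

\subsection{Symbols and the positive projector}

Let $\Psi^k$ be the space of Heisenberg pseudodifferential operators of
order $k$, and let $W^k$ be the associated Sobolev spaces. Thus $W^1$
consists of the $L^2$ sections with horizontal derivatives in $L^2$, and
$W^{-1}$ is its dual. Multiplication by a $C^1$ function is bounded on
$W^{\pm1}$. We use the following standard facts; see \cite{BG,Ponge,DH}
and \cite[Section~3.1]{RS}.

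\begin{itemize}
\item[(H1)] An operator $F\in\Psi^k$ maps $W^l$ to $W^{l-k}$. Its
  principal symbol $\widehat F$ is, at each point, a pair of operators in
  the two Schr\"odinger representations $T=\pm i$. The symbol is
  multiplicative, and it vanishes if and only if $F\in\Psi^{k-1}$. For
  $k\ge-1$, a horizontal derivative of order $j$ of the kernel of $F$ is
  $O(\mathbf d^{-4-k-j})$ off the diagonal. Here $\mathbf d$ is the
  Carnot--Carath\'eodory distance, whose balls of small radius $h$ have
  volume comparable to $h^4$.
\item[(H2)] The operator $S$ has invertible symbol. It is self-adjoint
  with discrete spectrum, and has $O(\lambda^2)$ eigenvalues in
  $[-\lambda,\lambda]$. Its powers, taken to be zero on $\ker S$, satisfy
  $|S|^w\in\Psi^{2w}$. In particular the inclusion $W^{l+j}\subset W^l$
  lies in the Schatten class $\fS_p$ for $p>4/j$.
\item[(H3)] As $t\to0$, the heat kernels of $S^2$ and of $\delta_Hd_H$ are
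  $O(t^\infty)$ in $C^\infty$ away from the diagonal. Near the diagonal,
  in a parallel frame of $V$, they agree up to such an error with the
  untwisted heat kernels tensored with the identity.
\end{itemize}

Let $P_+$ be the spectral projector of $S$ on $]0,+\infty[$, and $P_0$ the
projector on $\ker S$. By (H2), $P_+\in\Psi^0$. The operator $S$ is
negative on the range of $d_H$, so that
\begin{equation}\label{eq:Pd}
  P_+d_H=0,\qquad P_+\sD=SP_+ .
\end{equation}

In a local orthonormal frame $X_1$, $X_2=JX_1$ of $H$ one has
$[X_1,X_2]=-T$ modulo $H$. With $\Delta_H=-X_1^2-X_2^2$ this gives, up to
terms of lower order,
\begin{equation}\label{eq:symbols}
  \Box=\Delta_H-JT,\qquad S=2JT-\Delta_H .
\end{equation}
In each Schr\"odinger representation, $\Delta_H$ is a harmonic oscillator
with eigenvalue $2k+1$ on the Hermite function $h_k$. The endomorphism
$JT$ of $H\otimes\C$ has eigenvectors $v_\pm$ with eigenvalues $\pm1$.
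Hence
\begin{equation}\label{eq:levels}
  \widehat S(h_k\otimes v_\pm)=(\pm2-2k-1)\,h_k\otimes v_\pm .
\end{equation}
The only positive eigenvalue is $1$, and $\widehat P_+$ is the projector
on $h_0\otimes v_+$. All these symbols act as the identity on $V$.

Fix a connection on $H$, and let $\nabla$ be the resulting horizontal
derivative on $H\otimes V$. For a smooth section $m$ of
$\Hom(H\otimes H,H)$ we put
\[
  \Op(m)=S^{-1}P_+\,m\nabla\in\Psi^{-1}.
\]

\begin{lemma}\label{lem:sylvester}
  Let $Y=P_+Y(1-P_+)$ be a Heisenberg operator of integer order.
  \begin{enumerate}
  \item If $[S,Y]\in\Psi^k$, then $Y\in\Psi^{k-2}$.
  \item If $[S,Y]=P_+m\nabla(1-P_+)$ modulo $\Psi^0$, then $Y=\Op(m_1)$
    modulo $\Psi^{-2}$, where the smooth section $m_1$ depends only on
    $m$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The symbol of $[S,Y]$ is $\widehat Y(1-\widehat S)$, and $1-\widehat S$
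  is invertible on the range of $1-\widehat P_+$. This gives (1) by
  descending induction on the order of $Y$.

  For (2), write $m=m'+m''$, where $m'(\xi\otimes\cdot)$ commutes with $J$
  and $m''(\xi\otimes\cdot)$ anticommutes with $J$. Horizontal derivatives
  change the Hermite degree by one. So the symbols of $P_+m'\nabla$ and
  $P_+m''\nabla$ vanish on all the basis vectors except $h_1\otimes v_+$
  and $h_1\otimes v_-$ respectively. By \eqref{eq:levels}, $1-\widehat S$
  equals $2$ and $6$ on these vectors. Put $m_1=m'/2+m''/6$. Then (1)
  applies with $k=0$ to $Y-\Op(m_1)(1-P_+)$, and
  $\Op(m_1)P_+\in\Psi^{-2}$.
\end{proof}

\begin{prop}\label{prop:B}
  One has $[P_+,J]\in\Psi^{-2}$ and $P_+Jd_H\in\Psi^{-1}$. Moreover
  \begin{equation}\label{eq:AB}
    P_+X=AP_++B\quad\text{with}\quad A=SP_+JP_+,\quad B\in\Psi^0 .
  \end{equation}
  For any smooth function $f$, there are smooth sections $m_\tau$ and
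  $m_f$, independent of $\rho$, such that modulo $\Psi^{-2}$
  \begin{gather}
    B=\tfrac14P_+\tau(1-P_+)+\Op(m_\tau)+P_+Jd_H\delta_H,\label{eq:Bexp}\\
    P_+f(1-P_+)=\Op(m_f).\label{eq:fexp}
  \end{gather}
\end{prop}

\begin{proof}
  By \eqref{eq:SJ} and Lemma~\ref{lem:sylvester}, $P_+J(1-P_+)$ lies in
  $\Psi^{-2}$, and so does its adjoint. With \eqref{eq:Pd} this proves the
  first two claims. In particular $P_+\Box\in\Psi^0$.

  By \eqref{eq:basic} and \eqref{eq:Pd}, formula \eqref{eq:AB} holds with
  $B=B'+P_+Jd_H\delta_H$ and $B'=SP_+J(1-P_+)$. We have
  $[S,B']=P_+S\tau(1-P_+)$, and hence
  \[
    \bigl[S,\,B'-\tfrac14P_+\tau(1-P_+)\bigr]
    =\tfrac14P_+(\tau S+3S\tau)(1-P_+).
  \]
  Since $\tau$ anticommutes with $J$, \eqref{eq:symbols} shows that
  $\tau S+3S\tau+4\Box\tau$ is a differential operator of Heisenberg order
  one. Lemma~\ref{lem:sylvester} now gives \eqref{eq:Bexp}. It also gives
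  \eqref{eq:fexp}, because $[S,f]$ has Heisenberg order one.
\end{proof}

\subsection{The helicity form}

Let $\Xi=(|S|+P_0)^{1/2}\in\Psi^1$. We work in the Hilbert space
\[
  \cH=W^{-1}(M,H\otimes V),\qquad \|u\|=\|\Xi^{-1}u\|_{L^2}.
\]
Unless stated otherwise, operator norms and Schatten norms $\|\cdot\|_p$
refer to $\cH$. The flow preserves $H$, so $\Phi_t$ is a strongly
continuous group on $\cH$.

The operator $P=\sD S^{-1}\in\Psi^0$ is the orthogonal projector of $\cH$
on $\cK=\sD W^1$. The fields in $\cK$ satisfy $\delta_Hu=0$. Put
$P_-=P-P_+$ and $\cK_\pm=P_\pm\cH$, so that $\cK=\cK_+\oplus\cK_-$. The
\emph{helicity} is the Hermitian form on $\cK$ defined by
\[
  Q(\sD\alpha,v)=\langle\alpha,v\rangle,\qquad\text{that is}\qquad
  Q(u,u)=\|P_+u\|^2-\|P_-u\|^2 .
\]
By \eqref{eq:basic} we have $\Phi_t\sD=\sD\Phi_{-t}^*$. Therefore
\emph{the flow preserves $\cK$ and $Q$}.

The operator $A$ is skew-symmetric on $\cK_+$. By
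Proposition~\ref{prop:B}, $(P_+JP_+)A=-SP_+$ modulo $\Psi^0$. Hence its
maximal domain is $\cK_+\cap W^1$, and $\|Sv\|\le C(\|Av\|+\|v\|)$ on this
domain. It follows that $A$ is skew-adjoint, and by (H2) and min-max it
has $O(\lambda^2)$ eigenvalues of modulus at most $\lambda$. Thus
\begin{equation}\label{eq:schatten}
  \|(1+A/\Lambda)^{-1}\|_p\le C_p\,\Lambda^{2/p}
  \qquad(p>2,\ \Lambda\ge1).
\end{equation}
We also see from \eqref{eq:AB} that, for large $\Lambda$,
\begin{equation}\label{eq:compact}
  P_+(\Lambda+X)^{-1}=(\Lambda+A)^{-1}\bigl(P_+-B(\Lambda+X)^{-1}\bigr)
  \quad\text{is compact.}
\end{equation}

\subsection{Locality and relative traces}

Say that an untwisted operator $F$ has \emph{width} at most $\eps$ if its
kernel is supported within Riemannian distance $\eps$ of the diagonal. For
small $\eps$, we obtain a twisted operator $F^V$ by tensoring this kernel
with the parallel transport of $V$ along short paths. In a parallel frame,
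$F^V$ is $F\otimes1$. A partition of unity shows that $F\mapsto F^V$
preserves boundedness between Sobolev spaces and Schatten classes, and
that
\begin{equation}\label{eq:transport}
  (FG)^V=F^VG^V,\qquad \Tr F^V=r\Tr F ,
\end{equation}
for small widths and, in the second formula, for $F$ of trace class.

Each operator $F$ that we construct has a twisted version $F_\rho$ and an
untwisted version $F_1$.

\begin{defn}
  A bounded operator $F:W^k\to W^l$ is \emph{local modulo $\fS_p$} if, for
  every small $\eps$, there is a bounded untwisted operator $F^\eps$ of
  width at most $\eps$ such that $F_1-F^\eps$ and $F_\rho-(F^\eps)^V$ lie
  in $\fS_p$. It is \emph{local} if this holds with $p=1$. For a local
  operator on $\cH$ we put
  \[
    \TR F=\Tr\bigl(F_\rho-(F^\eps)^V\bigr)-r\Tr(F_1-F^\eps).
  \]
\end{defn}

By \eqref{eq:transport}, $\TR F$ does not depend on $F^\eps$, and it
equals $\Tr F_\rho-r\Tr F_1$ when $F$ is of trace class. Sums and products
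of local operators are local. Multiplications by endomorphisms of $H$ are
local, and so are the differential operators above. From (H3) and the
formula
\begin{equation}\label{eq:mellinS}
  S|S|^{-1-w}=\frac1{\Gamma(\frac{1+w}2)}
  \int_0^\infty Se^{-tS^2}\,t^{\frac{w-1}2}\,dt ,
\end{equation}
we see that $S|S|^{-1}$ and $S^{-1}$ are local, with smoothing errors. So
is $P_+=\frac12(1+S|S|^{-1}-P_0)$. The same then holds for all the
operators and remainders in Proposition~\ref{prop:B}.

\begin{prop}\label{prop:TR}
  One has $2\TR P_+=\tilde\eta(M,\rho)+\tilde b_0-\tilde b_1$.
\end{prop}

\begin{proof}
  Clearly $\TR1=0$ and $\TR P_0=\tilde b_1$. By (H3) and
  \eqref{eq:mellinS}, the twisted and untwisted kernels of $S|S|^{-1-w}$
  differ near the diagonal by a smooth kernel, which is entire in $w$.
  Hence $\TR(S|S|^{-1})$ is the relative eta invariant of $S$.

  The nonzero spectrum of $S$ is the union of those of $*D$ and of
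  $-\delta_Hd_H$. The relative eta invariant of $*D$ is
  $\tilde\eta(M,\rho)$, by the theorem of Albin and Quan
  \cite[Introduction and \S6]{AQ}. By (H3), the relative zeta function of
  $\delta_Hd_H$ takes the value $-\tilde b_0$ at zero.
\end{proof}

\section{Results on the unstable space}

We now bring in hyperbolicity. This section is devoted to the following
statement.

\begin{thm}\label{thm:unstable}
  There is a closed $\Phi_t$-invariant subspace $\cU\subset\cK$, made of
  fields tangent to $E_u$, with the following properties.
  \begin{enumerate}
  \item The map $P_+:\cU\to\cK_+$ is an isomorphism. If $\Pi$ is the
    projector of $\cH$ on $\cU$ along $\ker P_+$, this isomorphism
    conjugates $X|_\cU$ to
    \[
      \cA=A+B\Pi\quad\text{on }\cK_+ .
    \]
  \item The operator $B\Pi$ on $\cH$ is local modulo $\fS_p$ for some
    $p<2$.
  \item The function $\zeta_\rho$ has no pole in $\{\re s>0\}$, and
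    $\Sigma_\rho$ is the spectrum of $\cA$, counted with algebraic
    multiplicities. It has neither zeros nor poles on
    $i\R\setminus\{0\}$.
  \end{enumerate}
\end{thm}

\subsection{From hyperbolicity to an invariant graph}
\label{sec:graph}

\begin{lemma}\label{lem:contraction}
  Let $\alpha\in W^1$ be a horizontal form that vanishes on $E_u$. Then
  $\|\Phi_t^*\alpha\|_{W^1}\le C\|\alpha\|_{W^1}$ for $t\ge0$, and
  $\Phi_t^*\alpha\to0$ weakly in $W^1$ as $t\to+\infty$. The same holds in
  negative time for forms that vanish on $E_s$.
\end{lemma}

\begin{proof}
  Let $e$ be a local unit section of $E_u$, and put
  $\chi=\frac12g(\tau e,e)$. This is a $C^1$ function on $M$, and the
  expansion factor of $E_u$ is
  $j_t=\exp\int_0^t\chi\circ\varphi_{t'}\,dt'$. By the Anosov property,
  $\|d\varphi_t|_H\|\le Cj_t$ and $j_{t'}\le Ce^{-c(t-t')}j_t$ for
  $0\le t'\le t$. Hence $|d_H\log j_t|\le Cj_t$.

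  Locally $\alpha=f\,i_ed\theta$, and
  $\Phi_t^*\alpha=\pm j_t^{-1}(f\circ\varphi_t)\,i_ed\theta$ in parallel
  unitary frames of $V$. We get the pointwise bounds
  \[
    |\Phi_t^*\alpha|=j_t^{-1}|\alpha|\circ\varphi_t,\qquad
    |\nabla\Phi_t^*\alpha|\le C(|\alpha|+|\nabla\alpha|)\circ\varphi_t .
  \]
  The flow preserves the volume. So $\Phi_t^*\alpha$ is bounded in $W^1$
  and tends to zero in $L^2$. The argument for $E_s$ is the same.
\end{proof}

The splitting of $H$ is $C^1$, so $W^1$ is the direct sum of the two
spaces of forms in the lemma. By duality we obtain two facts.
\begin{itemize}
\item On the fields of $\cH$ tangent to $E_u$, the operators $\Phi_{-t}$,
  $t\ge0$, are uniformly bounded and tend weakly to zero.
\item The operator $X$ has no eigenvector in $\cH$ with eigenvalue in
  $i\R$. Indeed, for such a vector $u$, the modulus of
  $\langle u,\Phi_t^*\alpha\rangle$ would not depend on $t$.
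\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:unstable} (1)]
  Let $\cF$ be the closed invariant subspace of $\cK$ formed by the fields
  tangent to $E_u$. We claim that
  \begin{equation}\label{eq:strong}
    \|P_+\Phi_{-t}u\|\to0\qquad(t\to+\infty)
  \end{equation}
  if $u\in\cF$, and also if $u=\sD\alpha$ where $\alpha\in W^1$ vanishes
  on $E_u$. In the second case $\Phi_{-t}u=\sD\Phi_t^*\alpha$. So in both
  cases $\Phi_{-t}u$ tends weakly to zero. By \eqref{eq:compact}, the
  claim holds for $u^\Lambda=\Lambda(\Lambda+X)^{-1}u$. The uniform bounds
  above show that $\sup_{t\ge0}\|\Phi_{-t}(u-u^\Lambda)\|\to0$ as
  $\Lambda\to\infty$; in the second case one uses
  $u^\Lambda=\sD\,\Lambda(\Lambda-X^*)^{-1}\alpha$. This proves the claim.

  For $u\in\cF$ we deduce that
  \[
    Q(u,u)=Q(\Phi_{-t}u,\Phi_{-t}u)\le\|P_+\Phi_{-t}u\|^2\to0 .
  \]
  So $Q$ is negative semidefinite on $\cF$, and
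  \[
    \cU=\{u\in\cF\mid Q(u,u)=0\}
  \]
  is a closed invariant linear subspace. On $\cU$ we have
  $\|u\|^2=2\|P_+u\|^2$. Hence $P_+$ is injective on $\cU$, and
  $\Phi_{-t}\to0$ strongly on $\cU$.

  We turn to surjectivity. Consider $C_t=P_+\Phi_t$ on $\cK_+$. The
  invariance of $Q$ shows that $\|C_tv\|\ge\|v\|$, and that the Hilbert
  adjoint of $C_t$ is $C_{-t}$. So $C_t$ is invertible. Given $v\in\cK_+$,
  put $w_t=C_t^{-1}v$ and $u_t=\Phi_tw_t$. Then $\|w_t\|\le\|v\|$ and
  $P_+u_t=v$. Also $\|P_-u_t\|\le\|v\|$, because $Q(u_t,u_t)\ge0$.

  Let $u\in\cK$ be a weak limit point of $u_t$ as $t\to+\infty$. It
  satisfies $P_+u=v$ and $Q(u,u)\ge0$. If $\alpha\in W^1$ vanishes on
  $E_u$, then by \eqref{eq:strong}
  \[
    |\langle\alpha,u_t\rangle|=|Q(\Phi_{-t}\sD\alpha,w_t)|
    \le\|P_+\Phi_{-t}\sD\alpha\|\,\|v\|\to0 .
  \]
  Hence $u\in\cF$, and therefore $u\in\cU$.

  Finally, transfer the group $\Phi_t|_\cU$ to $\cK_+$. By \eqref{eq:AB}
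  its generator is a restriction of $\cA$. Being a bounded perturbation of
  $A$, the operator $\cA$ is itself a generator, so the two coincide.
\end{proof}

Note that $\cA$ has compact resolvent. Its eigenvalues have positive real
part, because $e^{-t\cA}$ tends strongly to zero. Note also that the
construction of $\cU$ and $\Pi$ commutes with direct sums of
representations.

\subsection{The generator in terms of the unstable direction}

Let $\sigma$ be the orthogonal reflection of $H$ that fixes $E_u$. Both
$\sigma$ and $\tau$ anticommute with $J$, so that
\[
  \tau\sigma=a+bJ
\]
with real functions $a,b$ of class $C^{2-}$. For a unit vector $e\in E_u$
we have $a=g(\tau e,e)$, and this is positive by \eqref{eq:adapted}.

We call an operator $\cH\to L^2$ \emph{negligible} if it is local and lies
in $\fS_p(\cH,L^2)$ for every $p>4$. The remainders in $\Psi^{-2}$ met
above are negligible. This class is stable under multiplication on the
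left by bounded endomorphisms of $H$, and on the right by $C^1$ ones. By
(H2), a negligible operator, seen as acting on $\cH$, lies in $\fS_p$ for
every $p>2$.

\begin{prop}\label{prop:generator}
  There are a local operator $F:\cH\to L^2$ and a negligible operator $E$
  such that
  \begin{equation}\label{eq:generator}
    B\Pi=\tfrac14(a+bJ)P_++FP_++E\Pi .
  \end{equation}
\end{prop}

We need two lemmas. Embed $M$ in a Euclidean space with coordinates $x_i$.
We extend functions on $M$ by a smooth retraction, and write $\partial_i$
for their partial derivatives.

\begin{lemma}\label{lem:commutators}
  If $c\in C^1(M)$ and $m$ is smooth, then $[\Op(m),c]$ is negligible. If
  $c\in C^{2-}(M)$, then $[P_+,c]-\sum_i(\partial_ic)[P_+,x_i]$ is
  negligible.
\end{lemma}

\begin{proof}
  A kernel of size $O(\mathbf d^{\kappa-4})$, with $0<\kappa\le1$, defines
  an operator in $\fS_p(L^2)$ for $p>4/\kappa$. Indeed, its part where
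  $\mathbf d\sim2^{-j}$ has operator norm $O(2^{-j\kappa})$ by Schur's
  test, and Hilbert--Schmidt norm $O(2^{j(2-\kappa)})$. Its $\fS_p$ norm
  is therefore $O(2^{j(4/p-\kappa)})$.

  An operator $E$ lies in $\fS_p(\cH,L^2)$ as soon as $E$ and $E\nabla^*$
  lie in $\fS_p(L^2)$, since $1+\nabla^*\nabla:W^1\to\cH$ is invertible.
  So it is enough to bound the kernel and its horizontal derivatives in
  the second variable $y$.

  The first kernel is that of $\Op(m)$ multiplied by $c(y)-c(x)$. By (H1)
  it is $O(\mathbf d^{-2})$, with derivatives $O(\mathbf d^{-3})$. The
  second kernel is that of $P_+$ multiplied by the Taylor remainder
  \[
    c(y)-c(x)-\sum_i\partial_ic(x)\,(y_i-x_i).
  \]
  For every $\beta\in\,]1,2[$ it is $O(\mathbf d^{\beta-4})$, with
  derivatives $O(\mathbf d^{\beta-5})$. We may thus take $\kappa$
  arbitrarily close to $1$. Both operators are local, because $\Op(m)$ and
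  $P_+$ are local with smoothing errors.
\end{proof}

\begin{lemma}\label{lem:Op}
  For smooth $m$, the operator $\Op(m)$ agrees on $\cU$ with a negligible
  operator.
\end{lemma}

\begin{proof}
  Choose finitely many smooth sections $m_j$ of $\Hom(H\otimes H,H)$, and
  $m^j$ of its dual, such that $m=\sum m^j(m)\,m_j$ for all $m$. For $m$
  of class $C^1$, put
  \[
    \Op'(m)=\sum m^j(m)\Op(m_j).
  \]
  This is linear over $C^1$ functions, and it agrees with $\Op(m)$ modulo
  $\Psi^{-2}$ when $m$ is smooth. For a section $w$ of $H$, let
  \[
    (w\tr)(\xi\otimes u)=g(\xi,u)\,w,\qquad
    n_w(\xi\otimes u)=g(u,w)\,\xi ,
  \]
  where $\xi$ stands for the direction of differentiation.

  Let $m$, $w$ and an endomorphism $\mu$ of $H$ be of class $C^1$. Then,
  modulo negligible operators:
  \begin{itemize}
  \item $\Op'(m\circ(1\otimes\mu))$ equals $\Op'(m)\mu$;
  \item $\Op'(w\tr)$ vanishes on $\cK$;
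  \item $\Op'(n_w)$ and $\Op'(Jn_w)$ vanish.
  \end{itemize}
  For smooth data, the first point is the Leibniz rule. The second holds
  because $\tr\nabla=-\delta_H$ up to order zero. The third holds because
  $n_w\nabla u=d_H(g(u,w))$ up to order zero, while $P_+d_H=0$ and
  $P_+Jd_H\in\Psi^{-1}$. General data are combinations of smooth ones with
  $C^1$ coefficients. In the first point, Lemma~\ref{lem:commutators}
  lets us move the coefficients of $\mu$ to the right.

  Now the common kernel of $1\otimes(1-\sigma)$ and $\tr$ in $H\otimes H$
  is the line spanned by $Je\otimes e$. The value of $n_{w'}+Jn_{w''}$ on
  this vector is $g(e,w')Je-g(e,w'')e$, which is arbitrary. So the $C^1$
  bundle map
  \[
    (m',w,w',w'')\longmapsto
    m'\circ\bigl(1\otimes(1-\sigma)\bigr)+w\tr+n_{w'}+Jn_{w''}
  \]
  is onto, and has a $C^1$ right inverse. We decompose $m$ in this way,
  and use that $1-\sigma=0$ on $\cU$.
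\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generator}]
  Write $Y\approx Y'$ if $Y-Y'$ agrees on $\cU$ with $FP_++E$, for some
  local $F:\cH\to L^2$ and some negligible $E$. This relation is preserved
  by multiplication on the left by bounded endomorphisms of $H$. By
  \eqref{eq:fexp} and Lemma~\ref{lem:Op},
  \[
    [P_+,x_i]=P_+x_i(1-P_+)-(1-P_+)x_iP_+\approx0 .
  \]
  Lemma~\ref{lem:commutators} then gives $P_+c\approx cP_+$ for every
  $c\in C^{2-}(M)$.

  The operator $P_+\tau P_+$ lies in $\Psi^{-1}$, since $\tau$ exchanges
  the lines of $v_+$ and $v_-$. On $\cU$ we have $\delta_H=0$ and
  $\sigma=1$. Therefore \eqref{eq:Bexp}, Lemma~\ref{lem:Op} and
  $[P_+,J]\in\Psi^{-2}$ give
  \[
    4B\approx P_+\tau\approx P_+\tau\sigma\approx P_+a+JP_+b
    \approx(a+bJ)P_+ .
  \]
  We conclude by composing with $\Pi$, as $P_+\Pi=P_+$.
\end{proof}

\subsection{From exponential decay to locality}

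The only factor in \eqref{eq:generator} that is not known to be local is
$\Pi$. We control it by the dynamics.

\begin{lemma}\label{lem:decay}
  There are constants $c,C>0$ such that, for $t\ge0$,
  \[
    \|\Phi_{-t}\Pi\|\le Ce^{-ct}\qquad\text{and}\qquad
    \|(1-\Pi)\Phi_tP\|\le C .
  \]
\end{lemma}

\begin{proof}
  By \eqref{eq:generator}, $B\Pi=\frac14P_+(a+bJ)$ on $\cK_+$, modulo
  compact operators. Let $a',b'$ be smooth and $C^1$-close to $a,b$. The
  operator $a'+b'J$ differs by a compact operator from
  $\Xi(a'+b'J)\Xi^{-1}$, whose real part on $\cH$ is at least $\min a'$.
  Since $a>0$, we can write $B\Pi=B_0+K$ on $\cK_+$, with $K$ compact and
  $\re B_0\ge c_0>0$.

  By Duhamel's formula, $e^{-\cA}$ is a compact perturbation of
  $e^{-(A+B_0)}$, which has norm at most $e^{-c_0}$. So the spectrum of
  $e^{-\cA}$ outside the disc of radius $e^{-c_0/2}$ consists of finitely
  many eigenvalues. They have modulus less than $1$, since $e^{-t\cA}\to0$
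  strongly. This proves the first estimate.

  The space $\cU$ is the graph of an isometry $I:\cK_+\to\cK_-$. Its
  $Q$-orthogonal in $\cK$ is therefore $\cU^\perp=\cU\oplus\cK_0$, where
  $\cK_0=\cK_-\ominus I\cK_+$. This space is invariant. The form $-Q$
  induces on $\cU^\perp/\cU\simeq\cK_0$ the Hilbert norm, so the flow is
  unitary on this quotient. Thus $\Phi_{-1}$ is triangular on $\cU^\perp$,
  with a unitary diagonal block and a diagonal block whose powers decay
  exponentially. Its powers are then bounded, and so is $\Phi_{-t}$ on
  $\cU^\perp$ for $t\ge0$. For $u\in\cK$ we get
  \[
    \dist(\Phi_tu,\cU)=\sup_{y\in\cU^\perp,\ \|y\|=1}|Q(u,\Phi_{-t}y)|
    \le C\|u\| .
  \]
  This is the second estimate, since $1-\Pi$ vanishes on $\cU$.
\end{proof}

\begin{lemma}\label{lem:Pi}
  The projector $\Pi$ is local modulo $\fS_q$ for some finite $q$.
\end{lemma}

\begin{proof}
  Let $\psi$ be a smooth endomorphism of $V$. We first show that
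  $[\Pi,\psi]\in\fS_q$, with $q$ independent of $\psi$. One off-diagonal
  block is $\Pi\psi(1-\Pi)=\Pi[P_+,\psi](1-\Pi)$, and it lies in $\fS_5$.

  For the other block put $\psi_t=\Phi_{-t}\psi\Phi_t$. This is an
  endomorphism of $V$ with the same supremum norm as $\psi$, and each of
  its $C^k$ norms grows at most exponentially in $t$. We have
  \[
    (1-\Pi)\psi\Pi=(1-\Pi)\Phi_t\,(\psi_tP)\,\Phi_{-t}\Pi,
  \]
  where
  \[
    \psi_tP=P\,\Xi\psi_t\Xi^{-1}+P[\psi_t,\Xi]\Xi^{-1}+[\psi_t,P].
  \]
  The operator $\Xi\psi_t\Xi^{-1}$ is bounded on $\cH$ uniformly in $t$.
  The last two terms lie in $\Psi^{-1}\subset\fS_5$. By the closed graph
  theorem, their $\fS_5$ norms are controlled by a fixed $C^k$ norm of
  $\psi_t$. By Lemma~\ref{lem:decay}, the $n$-th singular value of
  $(1-\Pi)\psi\Pi$ is therefore at most
  \[
    C_\psi\bigl(e^{-ct}+e^{Ct}n^{-1/5}\bigr)
  \]
  for every $t\ge0$. Taking for $t$ a small multiple of $\log n$ proves
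  the claim.

  We apply this to the flat bundle $V\oplus\C$, whose projector is
  $\Pi_\rho\oplus\Pi_1$. Let $\sum f_i^2=1$ be a smooth real partition of
  unity with supports of diameter at most $\eps$, and put
  $\Pi^\eps=\sum f_i\Pi_1f_i$. Then $\Pi_1-\Pi^\eps\in\fS_q$. Let
  $\psi_{ik}:\C\to V$ be $f_i$ times the $k$-th vector of a local parallel
  unitary frame. Modulo $\fS_q$ we obtain
  \[
    (\Pi^\eps)^V=\sum\psi_{ik}\Pi_1\psi_{ik}^*
    =\Pi_\rho\sum\psi_{ik}\psi_{ik}^*=\Pi_\rho .\qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unstable} (2)]
  The first two terms of \eqref{eq:generator} are local on $\cH$. For the
  third we use $E^\eps\Pi^\eps$ as an approximant. In the untwisted case
  the error is
  \[
    (E_1-E^\eps)\Pi^\eps+E_1(\Pi_1-\Pi^\eps),
  \]
  and the twisted case is the same by \eqref{eq:transport}. The first term
  is of trace class. In the second, $E_1\in\fS_{p_1}$ for every $p_1>2$,
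  and $\Pi_1-\Pi^\eps\in\fS_q$. We choose $p_1$ so close to $2$ that
  $1/p_1+1/q>1/2$, and apply H\"older's inequality.
\end{proof}

\subsection{From the spectrum to the zeros}

We recall the spectral description of $\zeta_\rho$ from \cite{DZ16}; see
also \cite[\S3.1]{DZ17}, and \cite{DGRS} for flat coefficients. The
resolvents
\[
  \mathcal R(s)=(s-X)^{-1}=\int_0^\infty e^{-st}\Phi_t\,dt
  \quad\text{on }H\otimes V,\qquad (s+T)^{-1}\quad\text{on }V,
\]
extend meromorphically from large $\re s$ to $\C$, as operators from
smooth sections to distributions. Their residues at a point $s_0$ have
finite ranks $k_1(s_0)$ and $k_0(s_0)$. The order of $\zeta_\rho$ at $s_0$
is
\begin{equation}\label{eq:order}
  k_1(s_0)-2k_0(s_0).
\end{equation}
Here we have used $d\theta$ to identify $H^*$ with $H$, and to trivialise
$\Lambda^2H^*$.

\begin{proof}[Proof of Theorem~\ref{thm:unstable} (3)]
  Let $u\in\cK$, and put $w(s)=(s-X)^{-1}u$ for large $\re s$. By
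  Lemma~\ref{lem:decay}, $(1-\Pi)w(s)$ extends holomorphically to
  $\{\re s>0\}$, with norm at most $C\|u\|/\re s$. By \eqref{eq:AB},
  \begin{equation}\label{eq:triangular}
    \Pi w(s)=\Pi(s-\cA)^{-1}\bigl(P_+u+B(1-\Pi)w(s)\bigr).
  \end{equation}
  So the resolvent of $X|_\cK$ is meromorphic in $\{\re s>0\}$. Its polar
  coefficients at $s_0$ take values in the generalised eigenspace
  $\cU(s_0)$ of $X|_\cU$, and its residue is the identity on that space.

  On smooth sections, \eqref{eq:basic} gives
  \begin{equation}\label{eq:resolvent}
    s\mathcal R(s)=1+\mathcal R(s)X
    =1+(s-X|_\cK)^{-1}\sD J+Jd_H(s+T)^{-1}\delta_H .
  \end{equation}
  Let $\re s_0>0$. As $T$ is skew-adjoint on $L^2$, we have $k_0(s_0)=0$.
  By \eqref{eq:resolvent}, the residue of $\mathcal R$ at $s_0$ takes
  values in $\cU(s_0)$. It is onto, since smooth fields are dense in $\cK$
  and $\cU(s_0)$ has finite dimension. Thus $k_1(s_0)=\dim\cU(s_0)$. With
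  \eqref{eq:order}, this identifies $\Sigma_\rho$ with the spectrum of
  $\cA$.

  Now let $s_0\in i\R\setminus\{0\}$. It is not in the spectrum of $\cA$.
  By \eqref{eq:triangular} and \eqref{eq:resolvent},
  $h\mathcal R(s_0+h)u$ stays bounded in $\cH$ as $h\to0^+$, for every
  smooth $u$. A pole at $s_0$ would then be simple, and its residue would
  give an eigenvector of $X$ in $\cH$. We excluded this in
  Section~\ref{sec:graph}, so $k_1(s_0)=0$.

  In the same way, a pole of $(s+T)^{-1}$ at $s_0$ would give a nonzero
  $f\in L^2$ with $Tf=-s_0f$. Then $Jd_Hf\in\cH$ lies in the kernel of
  $X-s_0$, so $d_Hf=0$. As $H$ is bracket generating, this forces $Tf=0$,
  a contradiction. Hence $k_0(s_0)=0$.
\end{proof}

\section{Results on the rho invariant}

We can now prove the main result. Recall the series $\vartheta_\rho$ and
$Z_\rho$ from \eqref{eq:series}.

\begin{thm}\label{thm:main}
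  Let $\theta$ be a contact form with Anosov Reeb flow on a closed
  connected three-manifold $M$, oriented by $\theta\wedge d\theta$. Let
  $\rho:\pi_1(M)\to U(r)$ be any representation. Then $\vartheta_\rho(t)$
  converges absolutely for $t>0$, and $Z_\rho(w)$ for $\re w>2$. Moreover
  there are $\kappa>0$ and a real number $\nu(\rho)$ such that:
  \begin{enumerate}
  \item $\vartheta_\rho(t)-r\,\vartheta_1(t)=\nu(\rho)+O(t^{\kappa/2})$ as
    $t\to0^+$;
  \item $Z_\rho-rZ_1$ extends holomorphically to $\{\re w>-\kappa\}$, and
    takes the value $\nu(\rho)$ at $w=0$;
  \item $\tilde\eta(M,\rho)=2\nu(\rho)+\tilde b_1-\tilde b_0$.
  \end{enumerate}
\end{thm}

In view of Proposition~\ref{prop:TR}, we have to prove (1) and (2) with
$\nu(\rho)=\TR P_+$.

\subsection{From the dynamical to the spectral count}

Take $p\in\,]1,2[$ as in Theorem~\ref{thm:unstable} (2), and put
$\kappa=2/p-1$. For large $\Lambda$ and $\re z=\pm1$, consider on $\cH$
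the operators
\[
  G(z)=(z+\cA/\Lambda)^{-1}P_+,\qquad R(z)=(z+X/\Lambda)^{-1}.
\]
In this subsection, implied constants are allowed to grow polynomially in
the variables $z$.

\begin{prop}\label{prop:count}
  For $\re z_i=\pm1$ and $\Lambda\to+\infty$, one has
  \[
    \TR\bigl(G(z_1)G(z_2)G(z_3)\bigr)
    =\frac{\TR P_+}{z_1z_2z_3}+O(\Lambda^{-\kappa}).
  \]
\end{prop}

\begin{proof}
  For $\re z=\pm1$ we have
  \[
    R(z)=\pm\Lambda\int_0^\infty e^{\mp\Lambda zt}\,\Phi_{\mp t}\,dt ,
  \]
  so $R(z)$ is uniformly bounded. Let $R^\eps$ be the same integral over
  $[0,\eps]$. In the untwisted case it has width at most $\eps$, and its
  twisted version is $(R^\eps)^V$. Moreover
  \begin{equation}\label{eq:Reps}
    R^\eps=R\,\bigl(1-e^{\mp\eps\Lambda z}\Phi_{\mp\eps}\bigr)
    =R\,\bigl(1+O(e^{-\eps\Lambda})\bigr).
  \end{equation}

  Put $N=B(1-\Pi)$. This operator is local modulo $\fS_p$. By
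  \eqref{eq:AB} we have $P_+X=\cA P_++N$, that is
  \begin{equation}\label{eq:dyson}
    G=P_+R+\Lambda^{-1}GNR .
  \end{equation}
  From \eqref{eq:schatten}, the resolvent identity and a Neumann series we
  get $\|G\|_l=O(\Lambda^{2/l})$ for every $l>2$. By \eqref{eq:dyson},
  $P_+R$ satisfies the same bound. Iterating \eqref{eq:dyson} gives
  \[
    G=\sum_{k=0}^2\Lambda^{-k}P_+R(NR)^k+\Lambda^{-3}G(NR)^3 .
  \]
  We insert this in the product of the three factors $G(z_i)$. By
  H\"older's inequality with $l=3$, a term with at least three factors $N$
  has trace $O(\Lambda^{-1})$. The other terms are words of length at most
  ten in $P_+$, $R$ and $N$. We fix $\eps$ so small that
  \eqref{eq:transport} holds up to width $10\eps$. We choose approximants
  $N^\eps$ and $P_+^\eps$, the latter with a smoothing error. On the
  twisted side we use their transports to $V$.

  Consider a word with one or two factors $N$. It carries a factor
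  $\Lambda^{-1}$ or $\Lambda^{-2}$. We make three replacements in turn.
  \begin{itemize}
  \item Replace $N$ by $N^\eps$. Each error term contains a fixed operator
    of $\fS_p$ and three factors $P_+R$. We estimate the latter in
    $\fS_{3p'}$, where $1/p+1/p'=1$. The trace changes by
    $O(\Lambda^{-1+2/p'})=O(\Lambda^{-\kappa})$.
  \item Replace $P_+$ by $P_+^\eps$. Each error term contains a fixed
    smoothing operator, so the trace changes by $O(\Lambda^{-1})$.
  \item Replace $R$ by $R^\eps$. Since
    $\|P_+^\eps R\|_3=O(\Lambda^{2/3})$, the trace changes by
    $O(\Lambda^2e^{-\eps\Lambda})$ in view of \eqref{eq:Reps}.
  \end{itemize}
  The resulting word has relative trace zero, by \eqref{eq:transport}.

  There remains the word $\prod_iP_+R(z_i)$. By the last replacement
  above, $\prod_iP_+^\eps R(z_i)$ has exponentially small relative trace.
  The difference of the two products is a sum of words with a smoothing
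  factor, which we bring to the front by cyclicity of the trace. If $F$ is
  smoothing, then
  \[
    FR(z)=z^{-1}F-(z\Lambda)^{-1}(FX)R(z)=z^{-1}F+O(\Lambda^{-1})
  \]
  in trace norm, and $FP_+$ and $FP_+^\eps$ are smoothing again. We can
  thus remove the three resolvents one after the other. So the difference
  has trace
  \[
    (z_1z_2z_3)^{-1}\Tr\bigl(P_+-(P_+^\eps)^3\bigr)+O(\Lambda^{-1}).
  \]
  The operator $(P_+^\eps)^3$ is itself an approximant of $P_+$ of small
  width. Subtracting $r$ times the untwisted formula from the twisted one
  therefore produces $\TR P_+$.
\end{proof}

\subsection{Theta and zeta function viewpoints}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  By Theorem~\ref{thm:unstable}, $\Sigma_\rho$ is the spectrum of $\cA$.
  It lies in the strip $0<\re s\le\|B\Pi\|$. The resolvent of $\cA$ lies
  in $\fS_l$ for $l>2$, so Weyl's inequality \cite{GK} gives
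  $\sum|s|^{-l}<\infty$ for $l>2$. This proves the convergence of both
  series. By Lidskii's theorem \cite{GK},
  \begin{equation}\label{eq:lidskii}
    \Tr\bigl(G(z_1)G(z_2)G(z_3)\bigr)
    =\sum_{s\in\Sigma_\rho}\ \prod_{i=1}^3(z_i+s/\Lambda)^{-1}.
  \end{equation}

  Let $\mathcal C$ be the oriented boundary of the strip $|\re z|\le1$.
  For $|\re x|<1$ one has
  \[
    e^{x^2/3}=\frac1{2i\pi}\int_{\mathcal C}\frac{e^{z^2/3}}{z+x}\,dz .
  \]
  We integrate Proposition~\ref{prop:count} against $e^{z_i^2/3}$ in each
  variable. The Gaussian decay on $\mathcal C$ absorbs the polynomial
  growth of the constants. With $t=\Lambda^{-2}$, this gives (1).

  Next put $\Theta_\rho(\Lambda)=\sum_{s\in\Sigma_\rho}(1+s/\Lambda)^{-3}$
  for $\Lambda>0$. Since $|1+s/\Lambda|\ge\max(1,|s|/\Lambda)$, this
  function is $O(\Lambda^3)$ near zero. For $2<\re w<3$, Fubini's theorem
  gives
  \[
    \int_0^\infty\Theta_\rho(\Lambda)\,\Lambda^{-w-1}\,d\Lambda
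    =\tfrac12\Gamma(w)\Gamma(3-w)\,Z_\rho(w).
  \]
  By \eqref{eq:lidskii} and Proposition~\ref{prop:count} with $z_i=1$, we
  have $\Theta_\rho-r\Theta_1=\TR P_++O(\Lambda^{-\kappa})$ at infinity.
  Hence
  \[
    \tfrac12\Gamma(w)\Gamma(3-w)\,(Z_\rho-rZ_1)(w)-\frac{\TR P_+}{w}
  \]
  extends holomorphically to $-\kappa<\re w<3$. The Gamma factor does not
  vanish, and it has a simple pole of residue $1$ at $w=0$. This gives
  (2). Finally (3) is Proposition~\ref{prop:TR}.
\end{proof}

\subsection{Applications and an example}

By \cite[Theorem~2.4]{APS2}, the rho invariant is an invariant of the
oriented manifold with its representation, and it measures the defect of
twisted signatures. Theorem~\ref{thm:main} turns this into a statement
about closed orbits.

\begin{cor}\label{cor:signature}
  The number $\nu(\rho)$ is the same for all Anosov contact forms that
  induce a given orientation on $M$. If $M$ is the oriented boundary of a
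  compact four-manifold $Y$ over which $V$ extends as a flat unitary
  bundle, then
  \[
    \sign(Y,\rho)=r\sign(Y)-\tilde b_1+\tilde b_0
    -2\lim_{t\to0^+}\Bigl(\sum_{s\in\Sigma_\rho}e^{ts^2}
    -r\sum_{s\in\Sigma_1}e^{ts^2}\Bigr).
  \]
\end{cor}

The constants in \eqref{eq:main} can be checked on the geodesic flow of a
closed oriented hyperbolic surface of genus $h$. Let $\rho$ be a character
with holonomy $e^{2i\pi x}$ along the fibre, where $0<x<1$. Selberg's
theory puts $\Sigma_\rho$ in bijection with the union of the spectra of the
automorphic Laplacians on $x$-differentials and on $(1-x)$-differentials,
through $s\mapsto s(1-s)$. The constant terms of their heat traces are
$(h-1)(x^2-\frac13)$ and $(h-1)((1-x)^2-\frac13)$. For the trivial
character one gets twice the spectrum on functions, with the point $s=0$
left out. Hence
\[
  \nu(\rho)=(h-1)\bigl(x^2+(1-x)^2\bigr)+1 .
\]
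Since $\tilde b_1-\tilde b_0=1-2h$, formula \eqref{eq:main} gives
$\tilde\eta(M,\rho)=1-4(h-1)x(1-x)$, the classical value for this circle
bundle. By Corollary~\ref{cor:signature}, the same value of $\nu(\rho)$
holds for every Anosov metric on the surface, although Selberg's theory no
longer applies.

\begin{rems}
  On a CR Seifert three-manifold one has $\tau=0$, and hence $B=0$. The
  space $\cK_+$ is then itself invariant, and Proposition~\ref{prop:count}
  holds with $\cA=A$. The spectrum of $A$ is imaginary. It corresponds to
  the holomorphic part of the spectrum of $*D$, which underlies the index
  series of \cite{BHR,Rumin24}. So the same space is counted in the
  periodic and in the hyperbolic case. In the hyperbolic case the term
  $\frac14a$ of \eqref{eq:generator}, which is half the expansion rate of
  $E_u$, moves the spectrum off the imaginary axis, where it becomes the
  set of zeros of $\zeta_\rho$.

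  The proof depends on the dimension in two places. The symbol of $S$ has
  a single positive eigenvalue, and the regularity $C^{2-}$ of $E_u$
  matches the exponent $2$ of the counting function. We make no claim in
  higher dimension. Nor do we determine the asymptotics of
  $\vartheta_\rho$ itself down to its constant term, which would give an
  absolute version of \eqref{eq:main}.
\end{rems}

\end{document}
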